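\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\def\E{\mathbb{E}}\def\F{\mathbb{F}}\def\K{\mathbb{K}}\def\SS{\mathbb{S}}
\def\N{\mathbb{N}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}\def\cU{\mathcal{U}}\def\cW{\mathcal{W}}\def\cZ{\mathcal{Z}}
\def\g{\mathfrak{g}}\def\oo{\mathfrak{o}}\def\ii{\mathbf{i}}
\def\Y{\mathbf{Y}}\def\T{\mathbf{T}}\def\A{\mathbf{A}}
\def\d{\delta}\def\e{\epsilon}

\title{The geometric Ramsey theorem in the plane over prime fields}
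\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the density version of the geometric Ramsey conjecture for circles in $\F_p^2$. If $p$ is large in terms of $k$ and $\e$, then every subset of $\F_p^2$ of density $\e$ contains a positive proportion of the congruent copies of any $k$ points on a circle of nonzero radius. The theorem of Lyall, Magyar and Parshall gives four such points in dimension $10$. Sun's theorem gives $k$ points in a dimension quadratic in $k$, with constants depending on the complexity of the configuration.

We also show that, after normalization, every set contains asymptotically as many congruent copies of such a configuration as similar copies. The main step is a generalized von Neumann theorem for averages along the circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The geometric Ramsey problem over finite fields}
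Erd\H{o}s et al.\ \cite{E73} showed that every Euclidean Ramsey set lies on a sphere, and Graham \cite{Gra94} conjectured the converse. P\'alv\"olgyi \cite{Pal26} has disproved this coloring conjecture, while Magyar and Sun \cite{MS26} have proved its density form in high dimensions. Their proof grew out of the following finite field problem.

For $x\in\F_p^d$ write $|x|^2=x\cdot x$. Two configurations are \emph{congruent} if an orthogonal map followed by a translation takes one to the other. A configuration is \emph{spherical} if it lies on a set $\{x\colon |x-z|^2=r\}$. Does every dense subset of $\F_p^d$ contain a congruent copy of every spherical configuration?

Pairs of points were treated by Iosevich and Rudnev \cite{IR07}, and nondegenerate $m$-dimensional simplices with $d>m$ by Parshall \cite{Par17}. Lyall, Magyar and Parshall \cite{LMP} treated $m+2$ points spanning $m$ dimensions for $d\geq 2m+6$. Sun developed higher order Fourier analysis on spheres \cite{SunA,SunC}, and used it in \cite{SunD} to treat all spherical configurations in large dimensions. For $k$ points on a circle his theorem requires $d\geq(2k+8)(15k+393)$, and its constants depend on the size of the coefficients in the affine relations among the points. He asked whether this dependence can be removed, and what the optimal dimension is \cite[Questions 1.2 and 1.3]{SunD}.

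The literature on the plane itself mostly counts the congruence classes that a set determines \cite{BIP14,PHSTX}; see \cite{CPQ26} on prescribed triangles. The difficulty is that the methods above apply the Cauchy--Schwarz inequality along cubes contained in a sphere. A circle contains no nondegenerate parallelograms apart from those formed by two diameters.

\subsection{Configurations on a circle}
We answer both of Sun's questions for configurations on a circle.

\begin{thm}[Geometric Ramsey theorem in the plane]\label{main}
For all $k\geq2$ and $\e>0$ there exist $\d>0$ and $p_0$ with the following property. Let $p\geq p_0$ be a prime and let $X\subseteq\F_p^2$ consist of $k$ points on a circle of nonzero radius. Then every $E\subseteq\F_p^2$ with $|E|\geq\e p^2$ contains at least $\d p^3$ congruent copies of $X$.
\end{thm}

The plane contains only $O(p^3)$ copies of $X$. The theorem applies, for example, to the unit square, and to regular polygons whenever they exist in $\F_p^2$.

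Identify $\F_p^2$ with the ring $\K_p=\F_p[\ii]$, where $\ii^2=-1$. Then $|z|^2=z\bar z$, and $z$ is invertible exactly when $|z|^2\neq0$. Rotations are the multiplications by elements of $\SS_p=\{u\colon|u|^2=1\}$. Distinct points on a circle of nonzero radius have invertible difference. We deduce Theorem \ref{main} from an asymptotic formula.

\begin{thm}[Congruent copies versus similar copies]\label{count}
Let $a_0,\dots,a_{k-1}\in\K_p$ be distinct points on a circle of nonzero radius, and let $f_i\colon\K_p\to\mathbb{C}$ be bounded by $1$. Then
$$\E_{x\in\K_p,\,u\in\SS_p}\prod_{i=0}^{k-1}f_i(x+a_iu)=\E_{x,u\in\K_p}\prod_{i=0}^{k-1}f_i(x+a_iu)+o(1),$$
where the error tends to $0$ as $p\to\infty$ at a rate depending only on $k$.
\end{thm}

Most of the paper is spent on the next result, in which the points need not lie on a circle.

\begin{thm}[Generalized von Neumann theorem along the circle]\label{gvn}
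For all $k\geq 2$ and $\e>0$ there exist $s$, $\d>0$ and $p_0$ with the following property. Let $p\geq p_0$ be a prime, let $a_0,\dots,a_{k-1}\in\K_p$ have invertible differences, and let $f_i\colon\K_p\to\mathbb{C}$ be bounded by $1$. If $\Vert f_0\Vert_{U^s}\leq\d$, then
$$\E_{u\in\SS_p}\Bigl|\E_{x\in\K_p}\prod_{i=0}^{k-1}f_i(x+a_iu)\Bigr|\leq\e.$$
\end{thm}

\begin{rem}
If $X$ lies on no circle, then some set of density $\gg_k1$ contains no copy of it; compare \cite[Lemma 17]{LMP}. Indeed, there are $c_i\in\F_p$ with $\sum c_i=0$, $\sum c_ia_i=0$ and $\sum c_i|a_i|^2=(p-1)/2$, and one can take
$$\{x\colon\Vert c_i|x|^2/p\Vert_{\R/\Z}\leq1/(10k)\text{ for all }i\}.$$
Theorem \ref{main} therefore completes the classification of unavoidable planar configurations with nonzero mutual distances. When $p\equiv3\bmod4$, this includes all planar configurations. We do not treat circles of radius zero or configurations spanning more than two dimensions, and our proof gives no bound for $p_0$.
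\end{rem}

\subsection{Organization of the paper}
We prove Theorem \ref{gvn} by induction on $k$, in the ultraproduct described in Section \ref{s:back}. In a minimal counterexample, any $k-1$ of the translated functions are independent over the nilfactor, while all $k$ are not.

Sections \ref{s:sat} and \ref{s:char} turn this correlation into exact multiplicative relations among functions of modulus one. The scheme of these two sections is that of OpenAI's work on Rokhlin's multiple mixing problem \cite{OAI26}: saturate a family of arrays by Austin's method \cite{Aus15}, move part of an array into the base, and label the resulting functions measurably. Our arrays are exchangeable, which permits shorter arguments. We give full proofs and use no result of \cite{OAI26}.

The contradiction in \cite{OAI26} comes from zero entropy and is specific to a single transformation. Ours comes from the arithmetic of the circle. In Section \ref{s:group} we show that the relations define an abelian group of transformations. In Section \ref{s:val} we use a valuation on its group ring, in the spirit of Bieri and Groves \cite{BG84}, to combine many relations along the circle into a single relation along an unrestricted direction. The Cauchy--Schwarz inequality applies to that relation.

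Section \ref{s:equi} proves the equidistribution theorem we need for nilsequences along the circle. It plays the role of the main theorem of \cite{SunA}, and we deduce it from Wang's measure rigidity theorem \cite{Wan18}. Theorems \ref{count} and \ref{main} follow. Section \ref{s:open} lists some open questions.

\subsection{Definitions and notations}
We write $[k]=\{0,\dots,k-1\}$, and $\Vert\cdot\Vert_{U^s}$ for the Gowers norms on $(\K_p,+)$. In a nilmanifold $G/\Gamma$, the group $G$ is connected and simply connected. A function is \emph{unimodular} if it has modulus one. Functions, $\sigma$-algebras and transformations are considered modulo null sets.

\section{Background material for ultraproducts}\label{s:back}

\subsection{The circle and the nilfactor}
Fix a sequence of primes tending to infinity and a nonprincipal ultrafilter. Let $\F$, $\K=\F[\ii]$ and $\SS$ be the ultraproducts of $\F_p$, $\K_p$ and $\SS_p$. The field $\F$ has characteristic zero. Internal finite sets carry their Loeb measures, and Fubini's theorem is used in Keisler's form \cite{Kei77}. Write $T^vf(x)=f(x+v)$.

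A line meets the circle in at most two points, so every $h\neq0$ has at most two representations $h=u+u'$ with $u,u'\in\SS$. Hence
\begin{equation}\label{ac}
\text{the law of $u+u'$, for $(u,u')\in\SS^2$, is absolutely continuous on $\K$.}
\end{equation}
Weil's bound for Kloosterman sums gives, for bounded $f,g$ and $c\in\K^\times$,
\begin{equation}\label{kl}
\E_{x\in\K,\,y\in\SS}f(x)g(x+cy)=\E f\cdot\E g.
\end{equation}

A bounded function on $\K$ is \emph{uniform} if all its Gowers norms vanish. A \emph{nilsequence} on $\K$ is the limit of functions $\phi(g(x_1+px_2)\Gamma)$, $(x_1,x_2)\in[p]^2$, where the filtered nilmanifold $G/\Gamma$ and the continuous function $\phi$ are fixed, and the polynomial sequence $g$ may vary with $p$. We use the inverse theorem of Green, Tao and Ziegler \cite{GTZ12} and its converse \cite{GTZ11} in the following form:
\begin{center}
\emph{a function is uniform if and only if it is orthogonal to all nilsequences.}
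\end{center}
The passage from intervals to $\F_p^2$ is the usual one. The map $x\mapsto x_1+px_2$ is a Freiman isomorphism on small boxes, and on either side the indicator of a box is approximable by trigonometric polynomials.

Let $\cZ$ be the $\sigma$-algebra generated by the nilsequences. Then $f$ is uniform if and only if $\E(f|\cZ)=0$. In particular $\cZ$ is translation invariant.

\begin{thm}\label{ultra}
Let $a_0,\dots,a_{k-1}\in\K$ have invertible differences and let $f_i$ be bounded. If one of the $f_i$ is uniform, then $\prod_iT^{a_iy}f_i$ is uniform for almost every $y\in\SS$.
\end{thm}

Theorem \ref{gvn} follows by taking the ultraproduct of a sequence of counterexamples. The case $k=2$ of Theorem \ref{ultra} follows by expanding $\E_y\Vert T^{a_0y}f_0\cdot T^{a_1y}f_1\Vert_{U^s}^{2^s}$ and applying (\ref{kl}) to the multiplicative derivatives of $f_0$ and $f_1$. Until the end of Section \ref{s:val} we make the following assumption, and seek a contradiction.

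\textbf{Assumption.} We have $k\geq3$, and Theorem \ref{ultra} holds for $k-1$. Its conclusion fails for $a_0,\dots,a_{k-1}$ and $f_0,\dots,f_{k-1}$, where $a_0=0$ and $f_0$ is uniform.

\subsection{Parameters and factors}
We need an unlimited supply of independent random translations. Let $\Theta=\SS^N\times\K^N$ with $N$ unbounded, and let $\Omega=\K\times\Theta$, with points $\omega=(x,\theta)$. On $\Omega$ we use the $\sigma$-algebra generated by the internal functions of $x$ and finitely many coordinates of $\theta$. Each measurable function thus involves only countably many of the uncountably many coordinates. The coordinates with values in $\SS$ are called \emph{directions}.

Choose a countable subfield $\F_1\subseteq\F$ such that $\K_1=\F_1[\ii]$ contains the $a_i$, and such that $\F_1$ contains $\sqrt{-1}$ if $\F$ does. Choose an internal map $\sigma\colon\K\to\SS$ with $h-\sigma(h)\in\SS$ whenever $h\in\SS+\SS$. A \emph{term} is a function $\Theta\to\K$ built from finitely many coordinates using addition, multiplication by elements of $\K_1$, and $\sigma$. Up to renaming coordinates there are countably many terms. For a term $v$, put $T^v(x,\theta)=(x+v(\theta),\theta)$ and $T^vF=F\circ T^v$. These maps commute and preserve the measure.

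We also write $\cZ$ for the $\sigma$-algebra on $\Omega$ generated by the functions $\phi(g_\theta(x_1+px_2)\Gamma)$, where $g_\theta$ depends internally on finitely many coordinates. It contains all functions of $\theta$. We have $\E(F|\cZ)=0$ if and only if almost every slice $F(\cdot,\theta)$ is uniform, because a nilsequence correlating with a slice can be chosen internally in $\theta$. Hence $\E(\cdot|\cZ)$ is computed slice by slice. So $\cZ$ is invariant under every $T^v$, and under permutations of finitely many coordinates of the same kind.

A \emph{factor} is a $\sigma$-algebra generated by $\cZ$ and countably many bounded functions. A coordinate is \emph{fresh} if the chosen generators of the factors under discussion do not involve it. If $F$ does not involve a fresh coordinate, then neither does its conditional expectation on the factor. By symmetry, it never matters which fresh coordinates are used.

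\section{Saturated pairs of factors}\label{s:sat}

For a fresh direction $y$, put $T_i=T^{a_iy}$ and
$$\Lambda(F_0,\dots,F_{k-1})=\E\Bigl(\prod_{i\in[k]}T_iF_i\Big|\cZ\Bigr).$$

\begin{defn}[Closed factors]
Let $\cC\subseteq\cA$ be factors and let $P=\E(\cdot|\cC)$. We say that $\cC$ is \emph{closed} in $\cA$ if
$$\Lambda(F_0,\dots,F_{k-1})=\Lambda(PF_0,\dots,PF_{k-1})$$
whenever all $F_i\in L^\infty(\cA)$ and at least one of them is $\cC$-measurable.
\end{defn}

Since $\cZ$-measurable multipliers can be pulled out, it is enough to check this for $F_i$ not involving $y$. So the induction hypothesis says that $\cZ$ is closed in every factor. If $\cC$ is closed in $\cA$, then testing against $\cC$-measurable functions in each place gives
\begin{equation}\label{indep}
\E\Bigl(\prod_{i\in I}T_iF_i\Big|\bigvee_{i\in[k]}T_i\cC\Bigr)=\prod_{i\in I}T_iPF_i\qquad\text{for all } I\subsetneq[k].
\end{equation}

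Below, $V$ denotes a finite nonempty set of terms in fresh coordinates, and $\cA^V=\bigvee_{v\in V}T^v\cA$.

\begin{defn}[Admissible and saturated pairs]
A pair $(\cA,\cB)$ of factors with $\cB\subseteq\cA$ is \emph{admissible} if $\cB^V$ is closed in $\cA^V$ for every $V$. An \emph{extension} of it is an admissible pair $(\cA',\cB')$ with $\cA\subseteq\cA'$ and $\cB\subseteq\cB'$ such that
$$\E(F|\cB'^V)=\E(F|\cB^V)\quad\text{for every $V$ and every }F\in L^2(\cA^V).$$
The pair is \emph{saturated} if $(\cA',\cA\vee\cB')$ is admissible for every extension $(\cA',\cB')$.
\end{defn}

\begin{lem}\label{sat}
Every admissible pair has a saturated extension.
\end{lem}
\begin{proof}
An extension of an extension is an extension. By martingale convergence, the join of an increasing sequence of extensions is admissible and extends each of them.

A \emph{test} for $(\cA,\cB)$ consists of a set $V$, an index $j\in[k]$, and a monomial $F$ in the translates by $V$ of the generators of $\cA$ and their conjugates. Up to renaming fresh coordinates there are countably many tests. The \emph{energy} of the test in an extension $(\cA',\cB')$ is the $L^2$ norm of
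\begin{equation}\label{energy}
H=\E\Bigl(T_jF\Big|\,T_j\cB'^V\vee\bigvee_{i\neq j}T_i\cA'^V\Bigr).
\end{equation}
It is bounded, and it does not decrease under further extension.

Build a sequence of extensions in which every test from every stage is visited infinitely often. At the $n$-th step, bring the energy of the current test within $1/n$ of its supremum over all extensions of the current pair. Let $(\cA,\cB)$ now denote the join of the sequence. No extension $(\cA',\cB')$ of it increases any energy. So the function $H$ in (\ref{energy}) is measurable with respect to $T_j\cB^V\vee\bigvee_{i\neq j}T_i\cA^V$. By $\cZ$-linearity and density, this holds for all $F\in L^2(\cA^V)$.

We show that $\cC=\cA^V\vee\cB'^V$ is closed in $\cA'^V$. Let $F\in L^\infty(\cA^V)$, $G\in L^\infty(\cB'^V)$, and $F_i\in L^\infty(\cA'^V)$ for $i\neq j$. With $FG$ in the $j$-th place, the value of $\Lambda$ is
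$$\E\Bigl(H\cdot T_jG\cdot\prod_{i\neq j}T_iF_i\Big|\cZ\Bigr).$$
Approximate $H$ by sums of products $T_jG'\prod_{i\neq j}T_iH_i$ with $G'\in L^\infty(\cB^V)$ and $H_i\in L^\infty(\cA^V)$. Since $\cB'^V$ is closed in $\cA'^V$, the contribution of such a product depends on $F_i$ only through $\E(H_iF_i|\cB'^V)$. It is therefore unchanged when $F_i$ is replaced by $\E(F_i|\cC)$. The products $FG$ span a dense subspace of $L^2(\cC)$, and the lemma follows.
\end{proof}

\begin{lem}\label{roll}
Let $(\cA,\cB)$ be saturated and let $y$ be a fresh direction. Put $\tilde\cA=\bigvee_iT_i\cA$, $\tilde\cB=\bigvee_iT_i\cB$ and $\cA_I=\bigvee_{i\in I}T_i\cA$. Then $(\tilde\cA,\tilde\cB\vee\cA_I)$ is admissible for every $I\subsetneq[k]$.
\end{lem}
\begin{proof}
We induct on $|I|$. The case $I=\emptyset$ is the admissibility of $(\cA,\cB)$ for the sets $V+\{a_iy\colon i\in[k]\}$.

Suppose that the lemma holds for $I$, that $|I|\leq k-2$, and that $j\notin I$. Apply (\ref{indep}) to $\cB^V\subseteq\cA^V$ and the proper subset $I\cup\{j\}$. We obtain
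$$\E(T_jF|(\tilde\cB\vee\cA_I)^V)=T_j\E(F|\cB^V)\quad\text{for }F\in L^\infty(\cA^V).$$
Thus $(\tilde\cA,\tilde\cB\vee\cA_I)$ is an extension of $(T_j\cA,T_j\cB)$. The latter pair is saturated, because $T_j$ preserves $\cZ$ and commutes with all translations. So $(\tilde\cA,\tilde\cB\vee\cA_I\vee T_j\cA)$ is admissible.
\end{proof}

Let $\cA_*$ be the factor generated by $f_0,\dots,f_{k-1}$. The pair $(\cA_*,\cZ)$ is admissible. From now on $(\cA,\cB)$ is a fixed saturated extension of it. In particular,
\begin{equation}\label{find}
\E(F|\cB^V)=\E(F|\cZ)\quad\text{for every $V$ and every }F\in L^2(\cA_*^V).
\end{equation}

\section{Characters of arrays}\label{s:char}

\subsection{Conditional laws}
Let $\xi$ be the sequence of generators of $\cA$, with $f_0,\dots,f_{k-1}$ among them. It takes values in a compact metric space. Given distinct fresh directions $y_1,\dots,y_m$ and positions $l_1,\dots,l_m\in[k]$, put
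$$v_w=\sum_{n=1}^m(a_{w_n}-a_{l_n})y_n,\qquad w\in[k]^m.$$
We call $(T^{v_w}\xi)_w$ an \emph{array}, and $\bigvee_wT^{v_w}\cB$ its \emph{base}. The entry $\xi$ itself sits at position $(l_1,\dots,l_m)$. A change of the positions only translates the array.

We study each array under its regular conditional law given its base. By (\ref{indep}), a subarray obtained by fixing some indices has the same conditional law given its own base as given the larger base. Write $\mu_\omega$ for the conditional law of $\xi$, and $\lambda_{\omega,y}$ for that of the \emph{line} $(T^{a_iy}\xi)_{i\in[k]}$. A \emph{square} is an array with $m=2$. Almost surely, its conditional law has the following two properties, and also those obtained by exchanging rows and columns.

\begin{enumerate}[(P1)]
\item Any $k-1$ columns are independent.
\item Let $I\subsetneq[k]$. For a function $F$ of one column, let $P^IF$ be its conditional expectation on the entries of that column in the rows $I$. If $F_l$ is a bounded function of column $l$ for each $l$, and $P^IF_l=F_l$ for some $l$, then $\E\prod_lF_l=\E\prod_lP^IF_l$.
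\end{enumerate}

Here (P1) is (\ref{indep}), and (P2) says that $\tilde\cB\vee\cA_I$ is closed in $\tilde\cA$, which is part of Lemma \ref{roll}. Both are first verified on countable dense sets of functions. We use (P2) as a rule: if $P^I$ is the outermost operator on one factor of the product, then an outermost $P^I$ may be added to or removed from any other factor.

We will repeatedly use the following consequence of the symmetry among directions.

\begin{itemize}
\item[(E)] Let $N_1,N_2,\dots$ be positive operators on $L^2(\mu_\omega)$, depending measurably on $\omega$, with $\sum_nN_n\leq1$. If they are permuted by permutations of directions, then they vanish almost surely.
\end{itemize}

Indeed, for each continuous $F$ the number $\int\langle N_nF,F\rangle\,d\omega$ is independent of $n$ and summable.

\subsection{Exact dependence}
For a line $(\eta_i)_{i\in[k]}$, let $D_j$ be the operator on $L^2(\eta_j)$ which conditions on $(\eta_i)_{i\neq j}$ and then on $\eta_j$. It is a positive contraction.

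\begin{lem}\label{proj}
Almost surely, $D_j$ is the conditional expectation on $\sigma(\eta_j)\cap\sigma(\eta_i\colon i\neq j)$.
\end{lem}
\begin{proof}
Take a square with $\xi$ at position $(j,j)$. Let $D$ and $D'$ be the operators at this entry for its column and its row. Put $P=P^{\{j\}}$ and $P'=P^{[k]\setminus\{j\}}$. For a bounded function $F$ of the entry, $DF=PP'PF$ and $D^2F=PP'PP'PF$.

Multiply either of these by bounded functions $F_l$ of the other columns and take the expectation. Since $k\geq3$, we can use (P2) to move each letter $P$ to one other column and each letter $P'$ to a second one. The two words give the same result. So $(D-D^2)F$ is orthogonal to all functions of the other entries of its row, which means that $D'(D-D^2)=0$.

For infinitely many directions, the operators $D-D^2$ therefore have mutually orthogonal ranges. They vanish by (E). So $D$ is a projection, and its range consists of the $F$ with $P'F=F$.
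\end{proof}

\begin{lem}\label{medial}
Almost surely, at each entry $(i,l)$ of a square the column and row operators $D_{il}$ and $D'_{il}$ commute. Let $B_{il}$ be the $\sigma$-algebra onto which $D_{il}D'_{il}$ projects. Then $B_{il}$ is contained in the join of the other $B$'s of its row, and also in the join of the other $B$'s of its column.
\end{lem}
\begin{proof}
Let $F_m$ be a bounded function of the entry $(i,m)$ for each $m$. Using (P2) with $I=\{i\}$ and $I=[k]\setminus\{i\}$, we get
$$\E\Bigl(D_{il}F_l\cdot\prod_{m\neq l}F_m\Bigr)=\E\Bigl(F_l\cdot\prod_{m\neq l}D_{im}F_m\Bigr).$$
Let $U$ be the operator which conditions a function of the entry $(i,l)$ on the rest of row $i$. By (P1) it maps into the tensor product of the $L^2$ spaces of those entries. The display says that $UD_{il}=(\bigotimes_{m\neq l}D_{im})U$. Hence $D_{il}$ commutes with $U^*U=D'_{il}$.

If $F$ is $B_{il}$-measurable, then $F=UF$ is fixed by $\bigotimes_{m\neq l}D_{im}$. It is also fixed by $\bigotimes_{m\neq l}D'_{im}$, because a function in the kernel of $D'_{im}$ is orthogonal to all functions of the rest of the row. So $F$ is measurable with respect to $\bigvee_{m\neq l}B_{im}$. Columns are treated in the same way.
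\end{proof}

The next lemma is a measurable form of Toyoda's theorem on medial quasigroups \cite{Toy41}.

\begin{lem}\label{toy}
Let $(\eta_{il})_{i,l\in[k]}$ be random variables with values in standard Borel spaces. Suppose that the entries of every $(k-1)\times(k-1)$ subarray are independent. Suppose also that each entry is a function of the rest of its row, and a function of the rest of its column. Then $L^2(\eta_{00})$ has an orthonormal basis of functions $\chi_{00}$, each of which extends to an array of unimodular functions $\chi_{il}(\eta_{il})$ with constant product along every row and every column.
\end{lem}
\begin{proof}
Call the entries with $i,l\geq1$ \emph{free}. They are independent and determine the array.

The variable $\eta_{00}$ is independent of the free entries with any one of them omitted. For instance, $\eta_{10}$ is independent of the free entries other than $\eta_{11}$. These entries determine $\eta_{20},\dots,\eta_{k-1,0}$, and once the latter are fixed, $\eta_{00}$ is a measure preserving function of $\eta_{10}$.

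Replace $\eta_{11}$ by an independent copy $\eta'_{11}$, obtaining a new array $\eta'$. By the last paragraph, $\eta'_{00}$ is independent of $\eta_{00}$, and each of them is independent of $\alpha=(\eta_{11},\eta'_{11})$.

\textbf{Claim 1.} $\eta'_{00}$ is a function of $\eta_{00}$ and $\alpha$.

The variable $\eta'_{00}$ is determined by $\eta'_{11}$, row $1$ and column $0$. So it is determined by $\eta'_{11}$ and the entries in $\{(1,l)\colon l\neq2\}\cup\{(i,0)\colon i\neq2\}$. By symmetry it is also determined by $\eta'_{11}$ and the transposed set of entries. The two sets avoid row $2$ and column $2$, and they meet in $\{(0,0),(1,1)\}$. Claim 1 follows by independence.

Thus $\eta'_{00}=L^{11}_\alpha(\eta_{00})$, where $L^{11}_\alpha$ is a measure preserving transformation. Its inverse is obtained by exchanging the two components of $\alpha$. Define $L^{il}$ similarly for each free entry.

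\textbf{Claim 2.} The random transformations $L^{il}$ all have the same law, and two independent samples from this law commute.

Resampling the entries $(1,1)$ and $(1,2)$ in the two possible orders shows that $L^{11}_\alpha$ and $L^{12}_\beta$ commute for independent $\alpha,\beta$.

Next, after resampling $\eta_{11}$, choose $\eta'_{12}$ so as to restore the original value of $\eta_{10}$. Since $\eta_{10}$ is independent of the free entries of $\eta'$, so is $\eta'_{12}$, and it has the law of $\eta_{12}$. So this is a legitimate resampling, with $\beta=(\eta_{12},\eta'_{12})$. Column $0$ has been restored, so $L^{12}_\beta L^{11}_\alpha(\eta_{00})=\eta_{00}$. The pair $(\alpha,\beta)$ is a function of row $1$ and $\eta'_{11}$, hence is independent of $\eta_{00}$. Therefore $L^{11}_\alpha=(L^{12}_\beta)^{-1}$, and $L^{11}$ and $L^{12}$ have the same law. The same holds for any two free entries in one row or one column. This proves Claim 2.

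For bounded $\psi$, consider the operator $F\mapsto\E_\alpha\psi(\alpha)F\circ L^{11}_\alpha$. These operators commute, are closed under adjoints, and have no common kernel. They are Hilbert--Schmidt, with bounded kernels $\E(\psi(\alpha)|\eta_{00},\eta'_{00})$. Take an orthonormal basis of joint eigenfunctions.

If $\chi_{00}$ is one of them, then resampling any free entry multiplies $\chi_{00}(\eta_{00})$ by a unimodular number depending only on the old and new values of that entry. Since $\eta_{00}$ and $\eta'_{00}$ are independent, $\chi_{00}$ is unimodular. Moreover,
$$\chi_{00}(\eta_{00})=\prod_{i,l\geq1}\chi_{il}(\eta_{il})$$
for some unimodular $\chi_{il}$. The left side is a function of $\eta_{10},\dots,\eta_{k-1,0}$, and the rows $1,\dots,k-1$ are independent. So $\prod_{l\geq1}\chi_{il}(\eta_{il})$ is a function of $\eta_{i0}$. Let $\chi_{i0}$ be its conjugate, and define $\chi_{0l}$ in the same way.
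\end{proof}

\subsection{A countable list of characters}
A \emph{relation} on a line $(\eta_i)$ is a tuple of unimodular functions $\chi_i(\eta_i)$ with constant product. Its entries are called \emph{characters}. We identify functions which differ by a scalar.

For a relation, the independence of any $k-1$ entries gives $|\E\chi_j|=\prod_{i\neq j}|\E\chi_i|$ for each $j$. As $k\geq3$, either all the $\chi_i$ have mean zero or all are constant. Relations form a group. So the characters in a given position are orthonormal, and each of them determines its relation.

\begin{coro}\label{extend}
Almost surely, a column character and a row character at the same entry of a square are either orthogonal or proportional. In the second case, their relations extend to an array of functions whose rows and columns are all relations.
\end{coro}
\begin{proof}
By Lemmas \ref{medial} and \ref{toy}, $L^2(B_{il})$ has an orthonormal basis of characters which extend to such arrays. Any other column character $\chi$ is orthogonal to $L^2(B_{il})$ and is fixed by $D_{il}$. Hence $D'_{il}\chi=0$, and $\chi$ is orthogonal to all row characters.
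\end{proof}

Let $\Pi^{y,l}$ be the projection of $L^2(\mu_\omega)$ onto the span of the characters for the line in direction $y$ with $\xi$ at position $l$. By Corollary \ref{extend}, these projections commute for distinct directions. Given infinitely many directions $y_n$, apply (E) to $\Pi^{y_n,l}\prod_{m\neq n}(1-\Pi^{y_m,l})$. We find that
\begin{equation}\label{rec}
\text{almost surely, each character for $(y_1,l)$ is one for some $(y_m,l)$, $m\neq1$.}
\end{equation}

Now fix fresh directions $y_1,y_2,\dots$, and positions $l_1,l_2,\dots$ taking every value infinitely often. Let $\cB^+$ be the join of the bases of the corresponding arrays. Call a coordinate \emph{old} if it is involved in $\cA$ or $\cB$, or is one of the $y_n$.

The characters of a line are countable in number and depend in a Borel way on its law. By the Lusin--Novikov theorem, we can list the nonconstant characters for all the $(y_n,l_n)$, without repetition, as $\chi_n(\omega,\cdot)$, $0\leq n<M(\omega)$. Here $M(\omega)\leq\infty$, and the list depends on $\omega$ in a $\cB^+$-measurable way, through $x$ and the old coordinates only. Put
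$$\cO=\{(\omega,n)\colon n<M(\omega)\},\qquad\Phi(\omega,n)=\chi_n(\omega,\xi(\omega)).$$
Give $\cO$ the product of the measure on $\Omega$ and the counting measure. Outside $\cO$ put $\Phi=0$.

We now regard further directions $y,y'$ as separate variables in $\SS$. A \emph{$y$-relation} is a tuple $o_i=(T^{a_iy}\omega,n_i)\in\cO$, $i\in[k]$, such that the functions $\chi_{n_i}(T^{a_iy}\omega,\cdot)$ form a relation for $\lambda_{\omega,y}$. Let $S_l(o)$ be the set of $y$ for which $o$ is the $l$-th entry of a $y$-relation.

\begin{prop}\label{list}
The following hold outside null sets.
\begin{enumerate}[(i)]
\item A $y$-relation is determined by any one of its entries together with the position of that entry. For each $o\in\cO$, some $S_l(o)$ has positive measure.
\item A $y$-relation and a $y'$-relation with a common entry extend to a $k\times k$ array in $\cO$ whose columns are $y$-relations and whose rows are $y'$-relations.
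\item Fix $n_0,\dots,n_{k-1}$. The event that $(o_i)$ is a $y$-relation is measurable with respect to $\bigvee_iT^{a_iy}\cB^+$, and so is the restriction of $\prod_i\Phi(o_i)$ to this event.
\item $\E(f_0\overline{\Phi(\cdot,n)}|\cB^+)\neq0$ for some $n$.
\end{enumerate}
\end{prop}
\begin{proof}
By (\ref{rec}), every nonconstant character for a further direction is in the list. Likewise, every member of the list is a character for one of infinitely many further directions. This gives (i), and (ii) follows from Corollary \ref{extend}. Part (iii) holds because the conditional law of the line given $\bigvee_iT^{a_iy}\cB^+$ is still $\lambda_{\omega,y}$.

For (iv), view $f_0$ as an element of $L^2(\mu_\omega)$. It has mean zero by (\ref{find}). Let $D^{(n)}$ be the operator $D_0$ for the $n$-th of infinitely many directions. By our Assumption, $D^{(n)}f_0\neq0$ with positive probability. If $D^{(1)}D^{(2)}f_0=0$ almost surely, then the vectors $D^{(n)}f_0$ are orthogonal. This gives $\sum_n\Vert D^{(n)}f_0\Vert^2\leq\Vert f_0\Vert^2$, which is impossible as the summands are identically distributed. So with positive probability $f_0$ is not orthogonal to $L^2(B_{00})$, and that space is spanned by characters.
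\end{proof}

\section{The group of transports}\label{s:group}

In this section we fix a typical value of the old coordinates, so that $\cO\subseteq\K\times\N$. Proposition \ref{list} (ii) is a commutation property for independent $y$ and $y'$. We need it for $y$ and $y'$ which are algebraically related.

\begin{prop}\label{comm}
The set $\cO$ is a countable disjoint union of measurable sets $\cU$ with the following property. There are a set $R\subseteq\SS$ of positive measure, and measure preserving bijections $t_i^y$ of $\cU$ for $y\in R$ and $i\in[k]$, such that
\begin{enumerate}[(i)]
\item $t_i^y$ lies over the translation $x\mapsto x+a_iy$, and $t_0^y$ is the identity;
\item $(t_i^yo)_{i\in[k]}$ is a $y$-relation for almost every $o\in\cU$;
\item any two of the maps $t_i^y$ commute.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: constructing the maps.}
Write $o\sim o'$ if $S_l(o)$ and $S_l(o')$ agree up to a null set for every $l$. By Proposition \ref{list} (ii) and Fubini's theorem, the entries of almost every relation are equivalent.

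Let $o$ be a typical point over $x$, and let $S_l(o)$ have positive measure. For $y,y'\in S_l(o)$, move from position $l$ to a position $l'\neq l$ along a $y$-relation, and then do the same along a $y'$-relation. The end point is equivalent to $o$, and it lies over $x+(a_{l'}-a_l)(y+y')$. By (\ref{ac}), no null set contains a positive proportion of these end points. So the class of almost every point has positive measure, and countably many classes cover $\cO$.

On one class, $S_l(o)$ agrees with a fixed set $R_l$. For almost every $y\in R_l$, almost every point of the class is the $l$-th entry of a $y$-relation. The $l'$-th entries of these relations form a subset of the class of positive measure, so $y\in R_{l'}$ almost surely. Hence the $R_l$ all agree with one set $R$. For almost every $y\in R$ we obtain bijections $t_i^y$ satisfying (i) and (ii). They preserve the measure because they are piecewise translations. By Proposition \ref{list} (ii), $t_i^y$ and $t_j^{y'}$ commute for almost every $(y,y')$.

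Call a subset of the class \emph{invariant} if it is preserved by all $t_i^y$ for almost every $y\in R$. The argument with end points shows that the level set of an invariant function through a typical point has positive measure. So the invariant $\sigma$-algebra is atomic. We take its atoms as the sets $\cU$.

\textbf{Step 2: the holonomy is countable.}
Fix $\cU$. Remove a null set from $R$, so that each $t_i^y$ with $y\in R$ commutes with $t_j^{y'}$ for all $j$ and almost every $y'$. Let $G$ be the group generated by these maps. Every $g\in G$ commutes with $t_j^{y'}$ for almost every $y'$. Let $\pi(g)\in\K$ be the translation under $g$.

If $g\in\ker\pi$, then its fixed point set is invariant, so it is null or conull. Thus distinct elements of $\ker\pi$ differ almost everywhere. They carry a fixed sheet $\cU\cap(\K\times\{n\})$ of positive measure to essentially disjoint sets of the same measure. Since $\cU$ is $\sigma$-finite, $\ker\pi$ is countable.

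\textbf{Step 3: commutativity.}
Consider the internal set of \emph{hexagons} $(y_1,\dots,y_6)\in\SS^6$ with
$$y_1+y_2+y_3=y_4+y_5+y_6.$$
Every nonzero element has at most two representations as a sum of two points of $\SS$. So there are $O(p^2)$ hexagons with $y_1$ and one other $y_j$ prescribed. By the Cauchy--Schwarz inequality there are $\asymp p^4$ hexagons in all, and an internal subset of $\SS$ of positive density contains a positive proportion of them. By rotational symmetry each $y_j$ is uniformly distributed. For $j\neq1$, its law given $y_1$ has bounded density.

Fix $i$ and write $t^y=t_i^y$. A hexagon in $R^6$ has the \emph{holonomy}
$$t^{y_1}t^{y_2}t^{y_3}(t^{y_4}t^{y_5}t^{y_6})^{-1}\in\ker\pi,$$
which is a measurable function of the hexagon by Fubini's theorem. Call a hexagon \emph{popular} if its holonomy is attained on a set of hexagons of positive measure. By Step 2, almost every hexagon in $R^6$ is popular. Almost every $y_1\in R$ belongs to a positive proportion of popular hexagons. Otherwise the exceptional $y_1$ would contain an internal set of positive density, and the hexagons in that set would give a contradiction.

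Take such a $y_1$ and any $g\in G$. There is a popular hexagon through $y_1$ for which $t^{y_2},\dots,t^{y_6}$ commute with $g$. Its holonomy is also that of a hexagon all of whose six maps commute with $g$. Hence $t^{y_1}$ commutes with $g$. After removing another null set from $R$, we have (iii).
\end{proof}

\section{Proof of the generalized von Neumann theorem}\label{s:val}

\subsection{Linear spans of points on the circle}
Put $\iota=\ii$ if $\K$ is a field, and $\iota=\ii\sqrt{-1}$ otherwise, where $\sqrt{-1}\in\F_1$. Let $\K_0=\Q[\iota]$. Then $\bar\iota=-\iota$ and $\K=\F\oplus\F\iota$. In the second case $\K\cong\F\times\F$ and $\K_0\cong\Q\times\Q$. In this subsection, spans are taken over $\K_0$.

\begin{lem}\label{span}
Let $B\subseteq\K_1^\times$ be finite and let $\d>0$. There are a finite family $(w_\alpha)_{\alpha\in I}$ in $\SS\cap\K_1$ and a finite set $C\subseteq\K_1^\times$ with the following property. If $I_1,I_2\subseteq I$ have density at least $\d$ and $b_1,b_2\in B$, then the spans of $\{b_1w_\alpha\colon\alpha\in I_1\}$ and $\{b_2w_\alpha\colon\alpha\in I_2\}$ contain a common element of $C$.
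\end{lem}
\begin{proof}
For $\tau\in\F_1$ and large integers $s>t$, put
$$P_\tau(s,t)=(\tau-s-\iota)(\tau-t+\iota),\qquad w_\tau(s,t)=\frac{\overline{P_\tau(s,t)}}{P_\tau(s,t)}=1+\frac{2\iota(s-t)}{P_\tau(s,t)}\in\SS.$$
Partial fractions give
$$\Bigl(1+\frac{2\iota}{s-t}\Bigr)w_\tau(s,t)=1+\frac{2\iota}{s-t}+\frac{2\iota}{\tau-s-\iota}-\frac{2\iota}{\tau-t+\iota}.$$
Take the alternating sum of this identity over a $2\times2$ grid in which both values of $s$ exceed both values of $t$. On the right only the second term survives, and by strict convexity it leaves a nonzero rational multiple of $\iota$. So the span of the four elements $w_\tau(s,t)$ contains $1$, and hence also the four elements $1/P_\tau(s,t)$.

Let $\tau_1,\dots,\tau_m$ be the coordinates of the elements of $B$ in the basis $1,\iota$. Choose four disjoint intervals of $L$ large integers each. A \emph{block} is a tuple $(t_r,s_r,t'_r,s'_r)_{1\leq r\leq m}$ in which $t_r<s_r<t'_r<s'_r$ lie in the four intervals respectively. Its value is $\prod_rw_{\tau_r}(s_r,t_r)w_{\tau_r}(s'_r,t'_r)$. Choose $n$ with $4^{-n}<\d^2/4$. Let $I$ be the set of $n$-tuples of blocks, and let $w_\alpha$ be the product of the values of the blocks of $\alpha$.

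Call $\alpha\in I_j$ \emph{typical} if it lies in a product of $4mn$ two-element sets contained in $I_j$. By Erd\H{o}s's theorem on complete partite hypergraphs \cite{Erd64}, if $L$ is large then every subset of $I$ of density $\d/2$ contains such a product. So the typical elements of each $I_j$ have density at least $\d/2$.

If these two sets had disjoint projections to each of the $n$ blocks, the product of their densities would be at most $4^{-n}$. Hence there are typical elements of $I_1$ and $I_2$ which agree in some block. For this block put $P_r=P_{\tau_r}(s_r,t_r)$, $P'_r=P_{\tau_r}(s'_r,t'_r)$ and $\Delta=\prod_rP_rP'_r$.

The span of the $w_\alpha$ over a product set is the product of the corresponding spans. So by the first paragraph, the span of $\{w_\alpha\colon\alpha\in I_j\}$ contains the product of any subfamily of the $1/P_r$ and $1/P'_r$. Since
$$P_r-P'_r\in(s'_r+t'_r-s_r-t_r)\tau_r+\K_0,$$
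it contains $1/\Delta$ and every $\tau_r/\Delta$. So it contains $b/\Delta$ for all $b\in B$. The element $b_1b_2/\Delta$ therefore lies in both of the spans in the statement. We let $C$ consist of all possible elements of this form.
\end{proof}

\subsection{Eliminating the circle}
Let $\cU$ and $R$ be as in Proposition \ref{comm}. For $u_1,u_2\in\SS$, let $Y$ be the set of $y\in R$ of the form $cu_1$ or $cu_2$ with $c\in\SS\cap\K_1$. Let $G$ now be the abelian group generated by the $t_i^y$ with $y\in Y$, and let $\pi\colon G\to\K$ be as before. Let $J$ be the ideal of the group ring $\Z[G]$ generated by the elements $\sum_it_i^y$, $y\in Y$.

\begin{prop}\label{elim}
There is a subset of $\SS$ of positive measure such that, for all $u_1,u_2$ in it, we have a congruence
\begin{equation}\label{cong}
1\equiv\sum_jm_jg_j\bmod J,\qquad m_j\in\Z,\quad g_j\in G,\quad\pi(g_j)\in\K_1^\times\cdot(u_1+u_2).
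\end{equation}
\end{prop}
\begin{proof}
Let $\e$ be the measure of $R$. Choose a set $Q\subseteq\SS\cap\K_0$ of more than $4k^2/\e$ elements, any two of which are linearly independent over $\Q$. Apply Lemma \ref{span} with $B=\{a_i-a_j\colon i\neq j\}$ and $\d=\e/(4k^2)$.

Call $u$ \emph{good} if $qw_\alpha u\in R$ for at least a proportion $\e/2$ of the pairs $(q,\alpha)\in Q\times I$. The good $u$ have measure at least $\e/2$. For good $u$, at least a proportion $\e/4$ of the $\alpha$ admit more than $k^2$ such values of $q$. Let $u_1,u_2$ be good and put $h=u_1+u_2$.

We may multiply each element of $C$ by a unit of $\K_0$. If $\K$ is a field, we make them all positive for some ordering of the group $(\K,+)$. Otherwise we make both of their coordinates in $\F\times\F$ positive for some ordering of $(\F,+)$. In either case, the additive semigroup $C^+$ generated by $C$ lies in $\K_1^\times$.

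Let $G_+=\pi^{-1}(C^+h)$. In $A=\Z[G]/J$, let $A_0$ be the subring spanned by $G_+$ and $\ker\pi$, and let $\mathfrak{m}$ be the ideal of $A_0$ spanned by $G_+$. It is enough to prove that $1\in\mathfrak{m}$.

Suppose not. Then the multiplicative set $1+\mathfrak{m}$ does not contain $0$, so it is disjoint from some prime ideal of $A$. Modulo this prime, $\mathfrak{m}$ remains a proper ideal of $A_0$. By Chevalley's extension theorem, the field of fractions has a valuation $\nu$ which is nonnegative on $A_0$ and positive on $\mathfrak{m}$. The elements of $G$ are units of $A$, so $\nu$ restricts to a homomorphism on $G$, and this vanishes on $\ker\pi$. Thus $\nu$ induces a $\Q$-linear map on the $\Q$-span of $\pi(G)$. Let $W$ be its kernel.

For $y\in Y$ we have $\sum_it_i^y=0$ in $A$. So two of the terms have the same valuation, and $by\in W$ for some $b\in B$. If $qw_\alpha u_1\in R$ for more than $k^2$ values of $q$, then two of them give the same $b$, and $\K_0bw_\alpha u_1\subseteq W$. One element $b=b_1$ therefore works for a set of $\alpha$ of density at least $\d$. The same holds for $u_2$ and some $b_2$.

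By Lemma \ref{span} there is $c\in C$ with $cu_1,cu_2\in W$. Hence $ch\in W$. A positive multiple of $ch$ is then $\pi(g)$ for some $g\in G_+$ with $\nu(g)=0$, a contradiction.
\end{proof}

\subsection{Completion of the proof}
We let the old coordinates vary again. Let $\cW$ be the join of the factors $T^v\cB$ over all terms $v$ in coordinates which are fresh for $(\cA,\cB)$. It contains $\cB^+$.

\begin{lem}\label{cs}
Let $h$ be a $\K$-valued coordinate which is not old. Let $c_1,\dots,c_s\in\K_1^\times$, let $\Psi_1,\dots,\Psi_s$ be bounded functions not involving $h$, and let $w\in L^\infty(\cW)$. Then
$$\E\Bigl(f_0\cdot w\cdot\prod_{j=1}^sT^{c_jh}\Psi_j\Bigr)=0.$$
\end{lem}
\begin{proof}
Take unused $\K$-valued coordinates $z_1,\dots,z_s$, and substitute
$$x\mapsto x+\sum_jz_j,\qquad h\mapsto h-\sum_jz_j/c_j.$$
The $j$-th factor then does not depend on $z_j$. Apply the Cauchy--Schwarz inequality $s$ times, duplicating $z_j$ to remove that factor. We are left with the integral of an $s$-fold multiplicative derivative of a translate of $f_0$, multiplied by a bounded function $w'$. Terms are closed under substitution, so $w'$ is $\cW$-measurable. Almost every derivative of $f_0$ is uniform, so the derivative is orthogonal to $\cZ$. By (\ref{find}) it is orthogonal to $\cW$.
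\end{proof}

\begin{proof}[Proof of Theorem \ref{ultra}]
Let $h$ be as in Lemma \ref{cs}. On the event $h\in\SS+\SS$, put $u_1=\sigma(h)$ and $u_2=h-\sigma(h)$. These are terms, and their laws on this event are absolutely continuous on $\SS$. By (\ref{ac}), for each $\cU$ the conclusion of Proposition \ref{elim} holds for a set of $h$ of positive measure.

Apply (\ref{cong}) to a typical point $o=(\omega,n)\in\cU$. Since $G$ is abelian, the element $g\sum_it_i^y$ of $J$ sends $o$ to the formal sum of the entries of the $y$-relation $(t_i^ygo)_i$. So in the free abelian group on $\cO$, the point $o$ is an integer combination of
\begin{itemize}
\item points $(T^{c_jh}\omega,n_j)$ with $c_j\in\K_1^\times$, and
\item sums of entries of $y$-relations based at points $T^v\omega$, where $v\in\K_1u_1+\K_1u_2$ and $y\in(\SS\cap\K_1)\{u_1,u_2\}$.
\end{itemize}
Call the finite list of coefficients, indices and terms in such an identity a \emph{certificate} for $n$. There are countably many certificates. By Proposition \ref{list} (iii), the event that a given certificate is valid is $\cW$-measurable, and on this event
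\begin{equation}\label{final}
\Phi(\cdot,n)=w\prod_jT^{c_jh}\Psi_j.
\end{equation}
Here $w$ is a bounded $\cW$-measurable function, and each $\Psi_j$ is a power of some $\Phi(\cdot,n_j)$ or of its conjugate.

By Fubini's theorem, for almost every $(\omega,n)\in\cO$ some certificate is valid for a set of $h$ of positive measure. Use infinitely many independent coordinates in the role of $h$. Then almost surely one of them admits a valid certificate. So the event $\{n<M\}$ is covered by countably many $\cW$-measurable events, on each of which an identity (\ref{final}) holds. Lemma \ref{cs} now gives $\E(f_0\overline{\Phi(\cdot,n)}|\cW)=0$ for every $n$. This contradicts Proposition \ref{list} (iv).
\end{proof}

\section{Equidistribution along the circle and proof of the main theorems}\label{s:equi}

\subsection{Polynomial sequences with $p$-adic coefficients}
Let $\oo$ be the ultraproduct of the rings $\Z_p$, modulo the elements divisible by every fixed power of $p$. Let $\varpi\in\oo$ be the class of $p$. Then $\oo$ is a complete discrete valuation ring whose residue field $\F$ has characteristic zero. By Cohen's theorem we may identify $\oo=\F[[\varpi]]$. In particular, elements of $\F$ are lifted to $\oo$ with all their algebraic relations intact. Put $\cP=\varpi^{-1}\F[\varpi^{-1}]$, so that $\oo[1/\varpi]=\cP\oplus\oo$.

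Let $G/\Gamma$ be a nilmanifold with rational Lie algebra $\g$, and let $p$ be large. The group $\Gamma[1/p]$ of all $p$-power roots of elements of $\Gamma$ is dense in $G(\Q_p)$, and it meets $G(\Z_p)$ in $\Gamma$. This gives a map
$$G(\Q_p)\to G(\Q_p)/G(\Z_p)=\Gamma[1/p]/\Gamma\subseteq G/\Gamma,\qquad g\mapsto[g].$$
It commutes with homomorphisms of nilmanifolds, and with left multiplication by $\Gamma[1/p]$.

Let $\T$ be the conic $u\bar u=1$, and let $\Y$ be an affine space $\A^m$ or a product $\A^m\times\T$. Write $\cP[\Y]=\cP\otimes_\F\F[\Y]$. For $g\in\g\otimes\cP[\Y]$, represent the coefficients by $p$-adic numbers and choose $y\in\Y(\Z_p)$ uniformly at random. The law of $[\exp g(y)]$ has a limit along the ultrafilter, which does not depend on the representatives.

\begin{thm}[Equidistribution on $\A^m$ and $\A^m\times\T$]\label{equi}
Suppose that $\eta(g)$ is nonconstant on $\Y$ for every nonzero Lie algebra homomorphism $\eta\colon\g\to\Q$. Then the limit law of $[\exp g(y)]$ is the Haar measure of $G/\Gamma$.
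\end{thm}

We deduce this from the following rigidity theorem.

\begin{thm}[Wang {\cite[Theorem 1.1]{Wan18}}]\label{wang}
Let $\Z^r$ act on a nilmanifold by automorphisms, and let $\mu$ be an ergodic invariant probability measure other than the Haar measure. Then some finite index subgroup $\Sigma$ has a nontrivial algebraic factor on which one of the following holds: the action is virtually cyclic, or the image of a $\Sigma$-ergodic component of $\mu$ has zero entropy under every element of $\Sigma$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{equi}]
\textbf{Step 1: removing the constant term.}
Over the algebraic closure, the monomials $x^\alpha u^n$ form a basis of the functions on $\Y$, where $n\in\Z$, and $n=0$ if $\T$ is absent. Let $\cP_0\subseteq\cP[\Y]$ consist of the functions in which the monomial $1$ does not occur. We claim that
\begin{equation}\label{fact}
\exp g=c\cdot\exp g'\cdot\kappa,
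\end{equation}
where $c\in\Gamma[1/p]$ is constant and bounded in $G$, where $g'\in\g\otimes\cP_0$, and where $\kappa$ has coefficients in $\oo$.

To see this, induct on the step, and lift a factorization from the quotient by the last term of the lower central series. The error is central. It splits into a part in $\cP_0$, an integral part, and a constant which may be taken in $\Z[1/p]\cap[0,1)$ in each coordinate. These are absorbed by the three factors.

Now $[\exp g]=c[\exp g']$, and $\eta(g')$ is the nonconstant part of $\eta(g)$. So we may assume that $g\in\g\otimes\cP_0$.

\textbf{Step 2: a group of symmetries.}
The squares have index two in $\F^\times$, so every number field in $\F$ has a quadratic extension in $\F$. One of $2,3,6$ is a square, so $\F$ contains a real quadratic field. In that field, take elements $\beta,\beta'$ with signs $(+,-)$ and $(-,+)$. One of $\beta,\beta',\beta\beta'$ is a square in $\F$. Adjoining its square root and making two more quadratic extensions, we get a number field $\mathbb{L}\subseteq\F$ with at least four complex places.

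By Dirichlet's theorem, $\mathbb{L}$ contains a free abelian group of units of rank two, and so does $\SS\cap\mathbb{L}[\ii]$. Let $U$ be the product of one such group for each coordinate of $\A^m$ and, if it is present, one for $\T$. The group $U$ acts on $\Y$ by multiplication and preserves the uniform measure.

The coordinates of $g$ lie in a finite dimensional $U$-invariant $\Q$-subspace $W\subseteq\cP_0$. The action on $W$ is semisimple, and its eigencharacters are Galois conjugates of nontrivial monomials $x^\alpha u^n$. Each of them takes values in algebraic units, and has image of rank at least two.

Let $\mathfrak{f}$ be the free nilpotent Lie algebra on $W^*$ of the same step as $\g$. Let $\hat g\in W^*\otimes W\subseteq\mathfrak{f}\otimes\cP_0$ be the canonical element. There is a homomorphism $\mathfrak{f}\to\g$ taking $\hat g$ to $g$. By the hypothesis it is onto modulo commutators, so it is onto. The group $U$ acts on $\mathfrak{f}$ by automorphisms, in such a way that $\hat g(\gamma y)=\gamma\hat g(y)$. Since the eigenvalues are units, we can choose a $U$-invariant lattice in $\exp(\mathfrak{f}\otimes\R)$ which maps into $\Gamma$. On the resulting nilmanifold, the limit law $\nu$ of $[\exp\hat g(y)]$ is $U$-invariant. It suffices to show that $\nu$ is the Haar measure.

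\textbf{Step 3: the horizontal torus.}
The nontrivial Fourier coefficients of $\nu$ on the horizontal torus are limits of averages of $e^{2\pi i[w(y)]}$ with $0\neq w\in W$. Write $w=\sum_{l\leq j}\varpi^{-l}w_l$, with $w_j$ nonconstant. If $j=1$, the limit vanishes by Weil's bound on a line or a conic. If $j\geq2$, average over the $y$ in a given class modulo $p^{j-1}$. This average vanishes unless $dw_j(y)=0$ modulo $p$, which happens with probability $O(1/p)$. So $\nu$ projects to the Haar measure on the horizontal torus.

That measure is ergodic for every finite index subgroup $\Sigma$ of $U$. Hence almost every ergodic component of $\nu$, and each of its $\Sigma$-ergodic components, also projects to it. A nontrivial algebraic factor has a nontrivial horizontal torus, which is a factor of ours. By Step 2 the action on that torus is not virtually cyclic. By Kronecker's theorem, some element of $\Sigma$ has positive entropy there for the Haar measure. Theorem \ref{wang} now shows that almost every ergodic component of $\nu$ is the Haar measure.
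\end{proof}

To apply Theorem \ref{equi} we make nilsequences periodic, using an idea of Manners \cite{Man14}.

\begin{lem}\label{per}
Every nilsequence on $\K$ bounded by $1$ can be approximated in $L^2$ by functions of the form $\phi([\exp g(x)])$. Here $\phi$ is a continuous function on a nilmanifold with $|\phi|\leq1$, we have $g\in\g\otimes\cP[\A^2]$ and $g(0)=0$, and $[\exp g(x)]$ depends only on $x\in\Z_p^2$ modulo $p$.
\end{lem}
\begin{proof}
Write the nilsequence as $\phi_0(g_0(x)\Gamma_0)$ for $x\in[p]^2$, where $g_0$ is a polynomial sequence in two variables in a filtered group $G_0$. The polynomial maps $\R^2\to G_0$ adapted to the filtration form a nilpotent Lie group $H$. Those taking $\Z^2$ into $\Gamma_0$ form a lattice $H_\Z$. So $g_0(p\,\cdot)=\beta\gamma$, with $\gamma\in H_\Z$ and $\beta$ in a fixed compact subset of $H$. Let $\beta_*$ be the limit of $\beta$.

Form the nilpotent group $G=\R^2\ltimes H$, in which $sqs^{-1}=q(\cdot-s)$, and its lattice $\Gamma=\Z^2\ltimes H_\Z$. For $s\in[0,1)^2$ and $q\in H$, put
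$$\phi(sq\Gamma)=\psi(s)\,\phi_0(\beta_*(s)q(0)\Gamma_0),$$
where $\psi$ is a continuous cutoff vanishing near the boundary of the square. The sequence
$$\gamma\cdot(x/p)=(x/p)\cdot\gamma(x/p+\cdot)$$
in $G$ is $p$-periodic modulo $\Gamma$. For $x\in[p]^2$, the value of $\phi$ on it is $\psi(x/p)\phi_0(g_0(x)\Gamma_0)+o(1)$.

This sequence is polynomial, and its coefficients lie in $p^{-O(1)}\Z_p$. As in (\ref{fact}), it factors as $\exp g\cdot\kappa$, with $g\in\g\otimes\cP[\A^2]$ and $\kappa$ integral. Its value at $0$ is integral, so $g(0)=0$.
\end{proof}

\subsection{Proof of Theorems \ref{count} and \ref{main}}
The hypothesis that the points lie on a circle enters only through the next lemma, which rests on \'Asgeirsson's ultrahyperbolic equation.

\begin{lem}\label{asg}
Suppose that $|a_i|^2=r$ for all $i$. Let $Q(x,u)=\sum_iP_i(x+a_iu)$ with $P_i\in\cP[\A^2]$. If $Q$ is constant on $\A^2\times\T$, then it is constant on $\A^2\times\A^2$.
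\end{lem}
\begin{proof}
We may assume that the constant is $0$, and that $Q\neq0$. Multiplication by $a_i$ is a similarity with squared ratio $r$, so the two Laplacians satisfy $\Delta_uQ=r\Delta_xQ$. Hence the part of $Q$ of highest degree in $x$ is harmonic in $u$, and it vanishes for $u\in\T$. A harmonic polynomial is a combination of $1$ and the powers $u^n$, $\bar u^n$. These are linearly independent on $\T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
It is enough to show that the two averages are equal in the ultraproduct. Translating $x$ by a multiple of $u$, we may assume that the circle is centered at $0$.

Both averages vanish if some $f_i$ is uniform. For the first this is Theorem \ref{ultra}, and for the second it is the Cauchy--Schwarz argument of Lemma \ref{cs}. So we may replace each $f_i$ by $\E(f_i|\cZ)$. By approximation and Lemma \ref{per}, we may then assume that $f_i(x)=\phi_i([\exp g_i(x)])$.

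Regard the $a_i$ as elements of $\F[\ii]\subseteq\oo[\ii]$, and put
$$g(x,u)=(g_i(x+a_iu))_{i\in[k]}.$$
Let $\mathfrak{h}$ be the smallest rational subalgebra of $\bigoplus_i\g_i$ with $g\in\mathfrak{h}\otimes\cP[\A^4]$. Let $\eta\colon\mathfrak{h}\to\Q$ be a nonzero homomorphism. Then $\eta(g)\neq0$ by minimality. As $g(0,0)=0$, the function $\eta(g)$ is nonconstant on $\A^4$. Extending $\eta$ linearly to $\bigoplus_i\g_i$, we see that $\eta(g)$ has the form considered in Lemma \ref{asg}. So it is also nonconstant on $\A^2\times\T$.

Theorem \ref{equi} therefore applies both on $\A^4$ and on $\A^2\times\T$. Both averages equal the integral of $\bigotimes_i\phi_i$ over the subnilmanifold corresponding to $\mathfrak{h}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=\{a_0,\dots,a_{k-1}\}$. By the density Hales--Jewett theorem \cite{FK91}, there is $n=n(k,\e)$ such that every subset of $[k]^n$ of density $\e/2$ contains a combinatorial line.

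Choose $x,u_1,\dots,u_n\in\K_p$ independently at random. With probability at least $\e/2$, the set of $w\in[k]^n$ with $x+\sum_ja_{w_j}u_j\in E$ has density at least $\e/2$. Each of the at most $(k+1)^n$ lines is mapped to a configuration $(x'+a_iu')_i$ with $(x',u')$ uniform in $\K_p^2$. Hence
$$\E_{x,u\in\K_p}\prod_i1_E(x+a_iu)\geq\frac{\e}{2(k+1)^n}.$$
By Theorem \ref{count}, for large $p$ the average over $u\in\SS_p$ is at least half of this bound. Distinct pairs $(x,u)\in\K_p\times\SS_p$ give distinct ordered congruent copies of $X$, and $|\SS_p|\geq p-1$.
\end{proof}

\section{Open questions}\label{s:open}

Our use of ultraproducts and of measure rigidity leaves the quantitative problem untouched.

\begin{ques}
How fast does the error in Theorem \ref{count} decay? Is it $O(p^{-c})$ for some $c=c(k)>0$?
\end{ques}

When $p\equiv1\bmod4$, a circle of radius zero is a pair of isotropic lines. Differences of its points need not be invertible, and Gowers norms no longer control the count.

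\begin{ques}
Does Theorem \ref{main} hold for circles of radius zero?
\end{ques}

The value of $s$ in Theorem \ref{gvn} is obtained by compactness.

\begin{ques}
Can one take $s=k-1$ in Theorem \ref{gvn} after moving the average over $u$ inside the absolute value, when $k\geq3$?
\end{ques}

\end{document}
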